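# Panel data models with interactive effects and few observations per effect

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper asks how much data is needed for inference on the slopes of a panel regression with interactive effects. The panel has $N$ units and $T$ periods, and $n$ of its cells are observed at random, with the balanced panel as a special case. We construct an estimator that is $\sqrt n$-consistent, asymptotically normal and correctly centered once $n/(N+T)$ exceeds a constant. Every unit and every period may therefore have a bounded expected number of observations. The ratio $N/T$ and the form of heteroskedasticity are unrestricted, and no model for the regressors is needed. If $n/(N+T)\to\infty$, however slowly, and the error variances are unit specific, a cross-fitted version attains the efficiency bound. Lower bounds show that the first condition is necessary up to the value of the constant and that the second is necessary as stated.

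## 1. Introduction

Consider the regression

$$y_{it}=x_{it}'\beta+\lambda_i'f_t+e_{it},\qquad i=1,\dots,N,\quad t=1,\dots,T,$$

where $x_{it}$ is a $K\times1$ vector of regressors, the loadings $\lambda_i$ and factors $f_t$ are unknown $r\times 1$ vectors, and $e_{it}$ is an idiosyncratic error. An individual intercept corresponds to a constant factor. The regressors may be related to the loadings and factors in any way.

The pair $(y_{it},x_{it})$ need not be recorded in every cell. Let $n$ be the expected number of recorded cells, and put

$$d=\frac{n}{N+T}.$$

There are about $r(N+T)$ incidental parameters in the sense of [19], so $d$ measures the number of observations available for each. In a balanced panel $d$ is of order $\min(N,T)$. In a large table with most cells empty it may stay bounded. We ask how large $d$ must be for unbiased $\sqrt n$ inference on $\beta$, and for efficient inference.

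One approach estimates the effects along with $\beta$. Least squares has a bias of order $1/N+1/T$, and the correction in [3] is justified when $T/N^2\to0$ and $N/T^2\to0$; see also [18]. Bai and Li [4] let the regressors load on the same factors as the outcome and maximize a Gaussian quasi-likelihood. Their estimator weights each unit by its inverse error variance, and they show that it is correctly centered if $\sqrt N/T\to0$. For unbalanced panels, [11] derives the limit of least squares when the observation probabilities are bounded away from zero and $N/T$ converges; see also [22]. When $N\ge T$, these results need the number of observations per unit to grow like a power of $N$. Higher-order orthogonality [5] and cross-fitting [8] relax such rate conditions in related models but do not remove them.

A second approach eliminates the loadings, by quasi-differencing [1, 14], by cross-sectional averages [21] or by projection on the regressors [13]. The moment estimators of [16] avoid incidental parameter bias for any $T$ by using observable proxies for the factors. These methods need many units in each period. In [10], both sides of a fixed network may have bounded degree. That paper treats a model with one interaction parameter and no regressors, and it needs a growing number of four-cycles. Weak factors, which we exclude, are studied in [2, 24].

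We obtain three results.

1. There is a constant $d_0$ such that $d\ge d_0$ suffices for a $\sqrt n$-consistent and correctly centered normal estimator. If $N,T\to\infty$, two-way clustered standard errors are valid (Theorems 2.1 and 2.2).
2. If $d\to\infty$ at any rate, the efficiency bound is attainable under unit-specific variances (Theorem 3.1). In the common shock model the bound is the variance found in [4]. It is now reached without the condition $\sqrt N/T\to0$.
3. The $\sqrt n$ rate is impossible if $d\to0$, and the bound is unattainable if $d$ stays bounded. For $N=T$ and $d\le1/4$, no estimator is even uniformly consistent (Theorem 4.1).

To our knowledge, the first result gives the first valid inference on $\beta$ in a regime where neither the loadings nor the factors can be estimated consistently.

The method rests on an exact moment condition. Noisy measurements of $\lambda_i$ and $f_t$ are taken from disjoint parts of the table. Their product is then unbiased for $\lambda_i'f_t$, up to row and column scales and a single $r\times r$ matrix, however large the noise is. Several ingredients are borrowed. The use of some outcomes as proxies and others as instruments goes back to [17] and underlies quasi-differencing. Rebuilding one block of a low-rank matrix from its neighbors appears in [20], and multiplicative two-way effects are differenced out in [15]. We also use cross-fitting [9], two-way clustering [7] and a cut-norm argument for sparse graphs in the manner of [12].

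We write $\|\cdot\|$ for the Euclidean or Frobenius norm. The integers $K$ and $r$ and the constant $L\geq1$ below are fixed. Everything else may vary with the sample size, and limits are taken along arbitrary sequences of models with $n\to\infty$.

Section 2 gives the model, the estimator and its limiting distribution. Section 3 treats efficiency and Section 4 the lower bounds. Section 5 covers computation and the number of factors, and Section 6 concludes. Proofs are in the appendices.

## 2. A panel of arbitrary shape and density

### 2.1. Assumptions

**Assumption A.** The vectors $\beta$, $\lambda_i$ and $f_t$ are nonrandom and have norm at most $L$.

**Assumption B.** The pairs $(x_{it},e_{it})$ are independent over $i$ and $t$, and

$$E\|x_{it}\|^8\le L,\qquad E(e_{it}|x_{it})=0,\qquad E(e_{it}^2|x_{it})\ge 1/L,\qquad E(e_{it}^4|x_{it})\le L.$$

**Remark 2.1.** The distribution of $x_{it}$ may be degenerate. Arbitrary bounded, strictly exogenous regressors are therefore covered by conditioning on them. The common shock equation $x_{it}=\gamma_i'f_t+\eta_{it}$ of [4] is another special case. The error variance may depend on $i$, $t$ and $x_{it}$.

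**Assumption C.** Cell $(i,t)$ is recorded when $D_{it}=1$. The $D_{it}$ are Bernoulli variables, independent of each other and of the regressors and errors, with

$$P(D_{it}=1)=p_{it}=p\,u_iv_t .$$

The unknown numbers $u_i$ and $v_t$ lie in $[1/L,L]$ and average to one over $i$ and over $t$, respectively.

**Remark 2.2.** We have $n=pNT$, $pT\ge d$ and $pN\ge d$. A balanced panel has $p_{it}=1$. The rate $p$ may tend to zero, and $u_i$ and $v_t$ may depend on $\lambda_i$ and $f_t$.

Divide the units into groups $I_1,I_2,I_3$ and the periods into groups $J_1,J_2,J_3$, with sizes that differ by at most one.

**Assumption D.**

(D.1) The average of $\lambda_i\lambda_i'$ over each $I_a$, and the average of $f_tf_t'$ over each $J_a$, have smallest eigenvalue at least $1/L$.

(D.2) For every block $I_a\times J_b$, every $h\in\mathbb R^K$ and every nonrandom matrix $\Gamma$ of rank at most $2r$, the block average of $E(x_{it}'h-\Gamma_{it})^2$ is at least $\|h\|^2/L$.

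**Remark 2.3.** These are the usual strong factor and noncollinearity conditions, imposed block by block. They concern the complete table and not its recorded part. Condition (D.2) holds whenever $\operatorname{Var}(x_{it})\ge I_K/L$. It excludes time-invariant and common regressors, which can be absorbed into the factor structure as in [4].

### 2.2. Moment restrictions

Call $I_1\times J_1$ the *target block*, and call $I_1\times J_2$ and $I_2\times J_1$ the *proxy blocks*. The cells with $i\in I_3$ or $t\in J_3$ form the *pilot region* $\mathcal P$. Let $\tilde\lambda_i$ and $\tilde f_t$ be bounded $r$-vectors computed from $\mathcal P$.

Put $U_{it}(b)=y_{it}-x_{it}'b$. For $i\in I_1$ and $t\in J_1$, define

$$a_{i0}=\sum_{s\in J_2}D_{is},\qquad a_i(b)=\sum_{s\in J_2}D_{is}U_{is}(b)\tilde f_s,$$

$$c_{t0}=\sum_{j\in I_2}D_{jt},\qquad c_t(b)=\sum_{j\in I_2}D_{jt}U_{jt}(b)\tilde\lambda_j .$$

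Let $\theta$ collect $b$ and the entries of an $r\times r$ matrix $H$, row by row. The generalized residual is

$$\rho_{it}(\theta)=a_{i0}c_{t0}\,U_{it}(b)-a_i(b)'H\,c_t(b). \tag{2.1}$$

Let $\mathcal F$ be generated by the pilot data and by $(D_{it},x_{it})$ on the target block. Define $\mu=p\sum_{s\in J_2}v_s$, $\nu=p\sum_{j\in I_2}u_j$ and

$$P=\frac p\mu\sum_{s\in J_2}v_s\tilde f_sf_s',\qquad Q=\frac p\nu\sum_{j\in I_2}u_j\tilde\lambda_j\lambda_j' .$$

**Proposition 2.1.** *Suppose that Assumptions A–C hold and that $P$ and $Q$ are invertible. Let $\theta_0$ consist of $\beta$ and $H_0=(QP')^{-1}$. Then $E[\rho_{it}(\theta_0)|\mathcal F]=0$ for every cell of the target block.*

*Proof.* Given $\mathcal F$, the variables $U_{it}(\beta)$, $(a_{i0},a_i(\beta))$ and $(c_{t0},c_t(\beta))$ are independent, because they come from different blocks. Their means are $\lambda_i'f_t$, $\mu u_i(1,P\lambda_i)$ and $\nu v_t(1,Qf_t)$. So the mean of (2.1) is $\mu\nu u_iv_t\lambda_i'(I_r-P'H_0Q)f_t=0$. ∎

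**Remark 2.4.** The identity holds in every finite sample and does not require the pilot to be consistent. The residual is a sum over recorded paths $s$–$i$–$t$–$j$ of length three. When $N=T$ and $d$ is bounded, the expected number of such paths is of order $n$, while that of four-cycles is bounded.

### 2.3. Estimation

*Step 1 (pilot).* Let $(\tilde\beta,\tilde\lambda_i,\tilde f_t)$ minimize $\sum_{\mathcal P}D_{it}(y_{it}-x_{it}'b-l_i'k_t)^2$ over vectors $b,l_i,k_t$ of norm at most $L$. Denote the residuals by $\tilde e_{it}$.

*Step 2 (weights).* Let $m_i=\sum_{s\in J_3}D_{is}$, and set

$$\tilde u_i=\frac{m_i}{N^{-1}\sum_jm_j},\qquad \tilde\sigma_i^2=\frac1{m_i}\sum_{s\in J_3}D_{is}\tilde e_{is}^2 .$$

Define $\tilde v_t$ like $\tilde u_i$, from the counts $\sum_{j\in I_3}D_{jt}$. Read $0/0$ as one, and truncate all three quantities to $[1/L,L]$. Put $\tilde\omega_i=\tilde\sigma_i^{-2}$.

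*Step 3 (instruments).* On the target block, fit each coordinate of $x_{it}$ by $\tilde\lambda_i'\phi_t+\psi_i'\tilde f_t$. Use least squares with weights $D_{it}\tilde\omega_i$, subject to $\|\phi_t\|,\|\psi_i\|\le L_1$. The constant $L_1$ depends only on $(L,K,r)$ and is specified in Lemma A.3. With $\tilde x_{it}$ the residual vector, put

$$z_{it}=\frac{D_{it}\tilde\omega_i}{\tilde u_i\tilde v_t}\begin{pmatrix}\tilde x_{it}\\ \tilde\lambda_i\otimes\tilde f_t\end{pmatrix}.$$

*Step 4.* Solve the $K+r^2$ equations

$$\sum_{i\in I_1}\sum_{t\in J_1}z_{it}\rho_{it}(\theta)=0. \tag{2.2}$$

Let $\hat\theta=(\hat\beta,\hat H)$ be the solution whose slope is closest to $\tilde\beta$. If there is no such solution, set $\hat\beta=\tilde\beta$. Ties in any step are broken measurably.

For standard errors, put $\hat\xi_{it}=z_{it}\rho_{it}(\hat\theta)$ and $\hat G=\sum z_{it}\,\partial\rho_{it}(\hat\theta)/\partial\theta'$. With sums over the target block, let

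$$\hat\Sigma=\sum_i\Big(\sum_t\hat\xi_{it}\Big)\Big(\sum_t\hat\xi_{it}\Big)'+\sum_t\Big(\sum_i\hat\xi_{it}\Big)\Big(\sum_i\hat\xi_{it}\Big)'-\sum_{i,t}\hat\xi_{it}\hat\xi_{it}' . \tag{2.3}$$

Let $\hat V$ be the upper left $K\times K$ block of $\hat G^{-1}\hat\Sigma\,\hat G'^{-1}$.

### 2.4. Asymptotic properties

**Theorem 2.1 (Convergence rate).** *There is a constant $d_0$, depending only on $(L,K,r)$, such that under Assumptions A–D and $d\ge d_0$,*

$$\hat\beta-\beta=O_p(n^{-1/2}).$$

**Theorem 2.2 (Limiting distribution).** *Under the conditions of Theorem 2.1, there are $\mathcal F$-measurable matrices $V$, with $nV$ and $(nV)^{-1}$ both $O_p(1)$, such that*

$$V^{-1/2}(\hat\beta-\beta)\xrightarrow{d}N(0,I_K).$$

*If also $\min(N,T)\to\infty$, then $n(\hat V-V)=o_p(1)$, and so $\hat V^{-1/2}(\hat\beta-\beta)\xrightarrow{d}N(0,I_K)$.*

**Remark 2.5.** No bias correction is made. When $d$ is bounded, the pilot error need not vanish, but it affects only the variance. The noise in the proxies then contributes to $V$ at first order, and (2.3) accounts for it. The rate and the normal limit also hold for bounded $T$, provided $d\ge d_0$. Only the variance estimator needs both dimensions to grow.

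## 3. Efficient estimation

### 3.1. Assumptions and estimation

We now let the variances be unit specific, as in [4]. Call a scalar array *tangent* if it has the form $\lambda_i'\phi_t+\psi_i'f_t$. Such arrays are the first-order effects of perturbing the loadings and factors.

Project each coordinate of the array $Ex_{it}$ on the tangent arrays, over the whole table and with weights $p_{it}/\sigma_i^2$. Denote the projection by $g^\perp_{it}$, and define

$$x^\perp_{it}=x_{it}-g^\perp_{it},\qquad \Omega=\frac1n\sum_{i=1}^N\sum_{t=1}^T\frac{p_{it}}{\sigma_i^2}\,E(x^\perp_{it}x^{\perp\prime}_{it}).$$

By (D.2), the eigenvalues of $\Omega$ are bounded away from zero.

**Assumption E.**

(E.1) $E(e_{it}^2|x_{it})=\sigma_i^2$.

(E.2) For $a=1,2,3$,

$$\frac1N\sum_{i=1}^N\Big\|\frac1T\sum_{t\in J_a}v_tE(x^\perp_{it})f_t'\Big\|^2+\frac1T\sum_{t=1}^T\Big\|\frac1N\sum_{i\in I_a}\frac{u_i}{\sigma_i^2}E(x^\perp_{it})\lambda_i'\Big\|^2\to0 .$$

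**Remark 3.1.** Condition (E.2) says that the groups are representative. In the common shock model $Ex^\perp_{it}=0$, so it holds for every split. For general regressors it holds in probability when the groups are drawn at random and $N,T\to\infty$. Indeed, the inner sums have bounded terms and vanish when extended to all $t$ or all $i$. The expression therefore has expectation $O(1/N+1/T)$.

Rotate the labels of the unit groups and of the period groups cyclically, so that each of the nine blocks serves once as the target. For rotation $k$, let $\hat\beta_k$ be the estimator of Section 2.3, and let $\hat S_k=\sum D_{it}\tilde\omega_i\tilde x_{it}\tilde x_{it}'$, summed over its target block. Define

$$\hat S=\sum_{k=1}^9\hat S_k,\qquad \hat\beta^*=\hat S^{-1}\sum_{k=1}^9\hat S_k\hat\beta_k .$$

### 3.2. Asymptotic properties

**Theorem 3.1 (Asymptotic representation).** *Under Assumptions A–E, if $d\to\infty$, then $\hat S/n-\Omega=o_p(1)$ and*

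$$\hat\beta^*-\beta=\Omega^{-1}\frac1n\sum_{i=1}^N\sum_{t=1}^T\frac{D_{it}}{\sigma_i^2}\,x^\perp_{it}e_{it}+o_p(n^{-1/2}).$$

**Corollary 3.1 (Limiting distribution).** *Under the same conditions, $\hat S^{1/2}(\hat\beta^*-\beta)\xrightarrow{d}N(0,I_K)$.*

**Proposition 3.1 (Efficiency bound).** *Suppose in addition that the errors are normal given the regressors and that $\Omega\to\bar\Omega$. Then the limit law of $\sqrt n(\hat b-\beta)$, for any regular estimator $\hat b$, is a convolution of $N(0,\bar\Omega^{-1})$ with another law. Hence $\hat\beta^*$ is efficient.*

**Remark 3.2.** In a balanced common shock model $x^\perp_{it}=\eta_{it}$, and $\Omega=N^{-1}\sum_i\sigma_i^{-2}E(\eta_{it}\eta_{it}')$. The leading term in Theorem 3.1 is then the one obtained in Theorem 2.2 of [4]. Our regularity conditions are stronger in some respects: we use bounded factors, independence over $i$, eighth moments of the regressors and (D.1). In return, $\min(N,T)\to\infty$ is the only condition on the shape of a balanced panel. For example, $T=\log\log N$ is allowed.

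## 4. Lower bounds

Take $K=r=1$, $L\ge4$, $N,T\ge3$ and $p_{it}=p$. Let $\mathcal M$ be the class of models that satisfy Assumptions A–D with the given $(N,T,p)$. Let $\hat b$ be any estimator. It may use the value of $p$.

**Theorem 4.1 (Necessary sample sizes).**

(i) *If $n\le\sqrt{NT}/2$, then $\sup_{\mathcal M}P(|\hat b-\beta|\ge1/4)\ge47/96$.*

(ii) *If $d\to0$, then $\liminf\sup_{\mathcal M}P(\sqrt n\,|\hat b-\beta|>w)\ge1/2$ for every fixed $w>0$.*

(iii) *If $d$ is bounded, then $(n\Omega)^{1/2}(\hat b-\beta)$ fails to converge to $N(0,1)$ along some sequence of models in $\mathcal M$ that have standard normal errors and satisfy Assumption E.*

**Remark 4.1.** By Theorem 3.1 and part (iii), the bound $\Omega^{-1}/n$ is attainable throughout the class exactly when $d\to\infty$. For $N=T$, part (i) and Theorem 2.2 show that a constant factor in the sample size separates inconsistency from $\sqrt n$ normal inference.

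## 5. Computing algorithm and the number of factors

Step 1 is a nonconvex least squares problem of the kind solved in [3, 11]. We make no claim that a particular algorithm finds its global minimum. The theory uses the pilot only through its boundedness and Lemma A.2, so any estimator computed from $\mathcal P$ with those properties can replace it. Step 3 is convex. In Step 4, the last $r^2$ equations are linear in $H$ for given $b$. Eliminating $H$ leaves $K$ equations in $b$, and each evaluation takes $O_p(n)$ operations.

The number of factors can be estimated even when $d$ is bounded. Let $\mathrm{SSR}(k)$ be the minimum in Step 1 with $k$ factors. Fix $r_{\max}\ge r$, put $\hat n=\sum D_{it}$, and define

$$\hat r=\min\big\{k:\ \mathrm{SSR}(k)\le \mathrm{SSR}(r_{\max})+\hat n^{3/4}(N+T)^{1/4}\big\}.$$

**Proposition 5.1.** *Under Assumptions A–D, $P(\hat r=r)\to1$ if $d$ exceeds a constant that depends only on $(L,K,r_{\max})$.*

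The results of Sections 2 and 3 therefore hold with $\hat r$ in place of $r$, after enlarging $d_0$.

## 6. Conclusion

With interactive effects, incidental parameters need not bias the estimation of slopes, whatever the shape of the panel. A large enough constant number of observations per effect gives $\sqrt n$ normal inference, and a diverging number gives efficiency.

We have assumed strong factors, independent errors, strictly exogenous regressors and observation probabilities of product form. The last assumption rules out sorting between the two sides of the table. We have not determined the smallest admissible $d_0$, and we report no evidence on finite sample performance.

## Appendix A. Proofs for Section 2

Put $\delta=d^{-1/2}$. The letters $c$ and $C$ denote positive constants that depend only on $(L,K,r)$, and "bounded" and $O(\cdot)$ refer to such constants. Inequalities between random quantities are claimed with probability tending to one, for $d\ge d_0\ge1$. We enlarge $d_0$ finitely many times.

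We use two standard facts. The first is the Efron–Stein inequality [6]. It states that $\operatorname{Var}F\le\frac12\sum_kE(F-F^{(k)})^2$ for a function $F$ of independent variables, where $F^{(k)}$ has the $k$th variable replaced by an independent copy. The second is that $E(\sum X_k)^4\le3(\sum EX_k^2)^2+\sum EX_k^4$ for independent centered $X_k$.

### A.1. The pilot and the instruments

**Lemma A.1.** *Let $\varepsilon_{it}$ be a function of $(x_{it},e_{it})$, possibly varying with $(i,t)$, such that $E\varepsilon_{it}^2\le C$. Then*

$$\sup_{|\alpha_i|\le1,\ |\alpha^*_t|\le1}\Big|\sum_{i,t}(D_{it}\varepsilon_{it}-p_{it}E\varepsilon_{it})\,\alpha_i\alpha^*_t\Big|\le Cn\delta .$$

*Proof.* Call the supremum $Z$ and the centered variables $\dot\varepsilon_{it}$. They are independent, and $\sum E\dot\varepsilon_{it}^2\le Cn$. The supremum is attained at one of $2^{N+T}$ sign vectors. Symmetrization and the maximal inequality for finitely many Rademacher sums [6] give

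$$EZ\le C(N+T)^{1/2}E\Big(\sum\dot\varepsilon_{it}^2\Big)^{1/2}\le Cn\delta .$$

By Efron–Stein, $\operatorname{Var}Z\le Cn$. Hence $P(Z>EZ+n\delta)\le C/(N+T)\to0$. ∎

The bound is uniform, so the multipliers may depend on the data. Term by term, it extends to polynomials in bounded row and column quantities, summed over any union of blocks. In particular,

$$\frac1n\sum D_{it}(1+e_{it}^2+\|x_{it}\|^4)\le C,\qquad \frac1n\sum D_{it}\alpha_i\le C\Big(\frac1N\sum_i\alpha_i+\delta\Big) \tag{A.1}$$

for all bounded $\alpha_i\ge0$. The same holds for columns.

**Lemma A.2.** *We have $\|\tilde\beta-\beta\|^2\le C\delta$. There are matrices $R_1,R_2$, bounded and with bounded inverses, such that*

$$\frac1N\sum_i\|\tilde\lambda_i-R_1\lambda_i\|^2+\frac1T\sum_t\|\tilde f_t-R_2f_t\|^2+\frac1N\sum_i|\tilde u_i-u_i|+\frac1T\sum_t|\tilde v_t-v_t|\le C\delta .$$

*The matrices $P$ and $Q$ and their inverses are bounded. Under (E.1), $N^{-1}\sum_i|\tilde\sigma_i^2-\sigma_i^2|\le C\delta^{1/2}$.*

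*Proof.* For given $(b,l,k)$, let $\Delta_{it}=x_{it}'(b-\beta)+l_i'k_t-\lambda_i'f_t$ and $q(b,l,k)=n^{-1}\sum_{\mathcal P}p_{it}E\Delta_{it}^2$. By Lemma A.1, uniformly over the feasible set,

$$\frac1n\sum_{\mathcal P}D_{it}\Delta_{it}^2=q+O(\delta),\qquad \frac1n\sum_{\mathcal P}D_{it}\{(e_{it}-\Delta_{it})^2-e_{it}^2\}=q+O(\delta). \tag{A.2}$$

The true values are feasible, so $q\le C\delta$ at the minimizer. Condition (D.2) on $I_3\times J_3$ gives $\|\tilde\beta-\beta\|^2\le C\delta$. It follows that

$$\sum_{\mathcal P}(\tilde\lambda_i'\tilde f_t-\lambda_i'f_t)^2\le CNT\delta. \tag{A.3}$$

Let $\Lambda$ and $F$ have rows $\lambda_i'$ and $f_t'$. Let a subscript 3 select the rows in the third group, and let $s_r$ denote the $r$th singular value. By (D.1) and (A.3), $s_r(\tilde\Lambda_3\tilde F_3')\ge c\sqrt{NT}$. The rows of both factors are bounded, so $s_r(\tilde\Lambda_3)\ge c\sqrt N$ and $s_r(\tilde F_3)\ge c\sqrt T$.

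Multiply $\tilde\Lambda\tilde F_3'-\Lambda F_3'$ on the right by $\tilde F_3(\tilde F_3'\tilde F_3)^{-1}$ and use (A.3). This gives $\|\tilde\Lambda-\Lambda R_1'\|^2\le CN\delta$, with the bounded matrix $R_1=(\tilde F_3'\tilde F_3)^{-1}\tilde F_3'F_3$. Consequently $s_r(\Lambda_3R_1')\ge c\sqrt N$, so $R_1^{-1}$ is bounded. The argument for $R_2$ is symmetric.

The matrix $P$ is within $O(\delta^{1/2})$ of $R_2$ times a weighted average of $f_sf_s'$ over $J_2$. So $P$ and $P^{-1}$ are bounded by (D.1). The same argument applies to $Q$.

Let $\mu_3=p\sum_{s\in J_3}v_s$, which is of exact order $n/N$. Lemma A.1, with the signs as row multipliers, gives

$$\sum_i|m_i-\mu_3u_i|\le Cn\delta. \tag{A.4}$$

Since the $u_i$ average to one, this proves the claim for $\tilde u_i$. The claim for $\tilde v_t$ is symmetric.

Under (E.1), Lemma A.1 gives $\sum_i|\sum_{s\in J_3}D_{is}(e_{is}^2-\sigma_i^2)|\le Cn\delta$. By (A.1), (A.2) and Cauchy–Schwarz, $\sum_{\mathcal P}D_{it}|\tilde e_{it}^2-e_{it}^2|\le Cn\delta^{1/2}$. Truncation cannot increase the error, so $\sum_im_i|\tilde\sigma_i^2-\sigma_i^2|\le Cn\delta^{1/2}$. Finally, (A.4) allows us to replace $m_i$ by $\mu_3u_i$. ∎

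From here to the end of Appendix A, sums over $i$ and $t$ run over the target block. Put

$$\langle g,g^*\rangle=n^{-1}\sum D_{it}\tilde\omega_i\,g_{it}g^{*\prime}_{it},\qquad \|g\|_n^2=\operatorname{tr}\langle g,g\rangle .$$

A tangent array is called bounded if its coefficients $\phi_t$ and $\psi_i$ are bounded.

Consider a block or the whole table, with weights $\varpi_iv_t$ and $\varpi_i\in[L^{-2},L^2]$. The weighted projection of an array $w_{it}$ on the tangent arrays has coefficients

$$\phi_t=\Big(\sum_i\varpi_i\lambda_i\lambda_i'\Big)^{-1}\sum_i\varpi_i\lambda_iw_{it},\qquad \psi_i=\Big(\sum_tv_tf_tf_t'\Big)^{-1}\sum_tv_tf_t(w_{it}-\lambda_i'\phi_t).$$

When $w_{it}$ is a coordinate of $Ex_{it}$, (D.1) bounds these coefficients by a constant $C_0$.

**Lemma A.3.** *Let $L_1$ be $C_0$ times the bound on $\|R_1^{-1}\|$ and $\|R_2^{-1}\|$ in Lemma A.2. Let $x^\circ=x-g^\circ$, where each coordinate of $g^\circ$ is a tangent array, possibly random, with coefficients bounded by $C_0$. Let $\kappa$ be the supremum of*

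$$\Big\|n^{-1}\sum p_{it}\tilde\omega_i(Ex_{it}-g^\circ_{it})g_{it}\Big\|$$

*over tangent arrays $g$ with coefficients bounded by one. Then, for all bounded tangent arrays $g$,*

$$\|\tilde x-x^\circ\|_n+\|\langle\tilde x,g\rangle\|\le C(d^{-1/8}+\kappa^{1/2}).$$

*Proof.* Consider one coordinate. Lemma A.1 gives $\|x^\circ\|_n\le C$, and $|\langle x^\circ,g\rangle|\le C(\kappa+\delta)$ for all bounded tangent $g$.

By Lemma A.2 and (A.1), replacing $(\tilde\lambda_i,\tilde f_t)$ by $(R_1\lambda_i,R_2f_t)$ moves an array $\tilde\lambda_i'\phi_t+\psi_i'\tilde f_t$ with bounded coefficients by at most $Cd^{-1/4}$ in $\|\cdot\|_n$. We use this twice. First, $g^\circ$ is that close to a feasible fit in Step 3, so $\|\tilde x\|_n\le\|x^\circ\|_n+Cd^{-1/4}$. Second, the actual fit is that close to a bounded tangent array. So $\|\tilde x-x^\circ-g\|_n\le Cd^{-1/4}$ for some bounded tangent $g$.

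Together these give $\|x^\circ+g\|_n^2\le\|x^\circ\|_n^2+Cd^{-1/4}$. Hence $\|g\|_n^2\le C(d^{-1/4}+\kappa)$, which bounds $\|\tilde x-x^\circ\|_n$. The other bound follows by Cauchy–Schwarz, since $\kappa\le C$. ∎

### A.2. The moment function

Write $E_*$, $\operatorname{Var}_*$ and $|\cdot|_q$ for the mean, variance and $L^q$ norm given $\mathcal F$. We work on the $\mathcal F$-measurable event on which the preceding conclusions hold. Define

$$M(\theta)=\frac1{n\mu\nu}\sum z_{it}\rho_{it}(\theta),\qquad \bar M(\theta)=E_*M(\theta),\qquad G=-\frac{\partial\bar M(\theta_0)}{\partial\theta'} .$$

Partition $G$ according to $(b,H)$, and put $\hat\Omega=\langle\tilde x,\tilde x\rangle$.

**Lemma A.4.** *The matrices $G$, $G^{-1}$, $G_{22}^{-1}$ and $\hat\Omega^{-1}$ are bounded, and $\|G_{11}-\hat\Omega\|+\|G_{12}\|\le Cd^{-1/8}$.*

*Proof.* Put $h=b-\beta$, and define the bounded matrices

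$$X_i=\frac p\mu\sum_{s\in J_2}v_s\tilde f_sEx_{is}',\qquad X^*_t=\frac p\nu\sum_{j\in I_2}u_j\tilde\lambda_jEx_{jt}' .$$

As in Proposition 2.1,

$$\bar M(\theta)=\frac1n\sum z_{it}u_iv_t\big\{\lambda_i'f_t-x_{it}'h-(P\lambda_i-X_ih)'H(Qf_t-X^*_th)\big\}.$$

Differentiating gives

$$G=\frac1n\sum z_{it}u_iv_t\,w_{it}',\qquad w_{it}=\begin{pmatrix}x_{it}-X_i'H_0Qf_t-X_t^{*\prime}H_0'P\lambda_i\\ P\lambda_i\otimes Qf_t\end{pmatrix}. \tag{A.5}$$

Apart from $x_{it}$, every term in $w_{it}$ is a bounded tangent array. The array $u_iv_t/(\tilde u_i\tilde v_t)-1$ is bounded and has norm $O(d^{-1/4})$. By Cauchy–Schwarz and (A.1),

$$G=\big\langle(\tilde x',(\tilde\lambda\otimes\tilde f)')',\,w\big\rangle+O(d^{-1/4}).$$

In particular, $G$ is bounded.

Apply Lemma A.3 with $g^\circ$ the projection of $Ex$ on the target block, using weights $u_i\tilde\omega_iv_t$. Then $\kappa=0$, and the claims for $G_{11}$ and $G_{12}$ follow. Lemma A.1 and (D.2) give $\langle x^\circ,x^\circ\rangle\ge cI$, and therefore $\hat\Omega\ge cI$.

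Finally,

$$G_{22}=(R_1\otimes R_2)\langle\lambda\otimes f,\lambda\otimes f\rangle(P\otimes Q)'+O(d^{-1/4}).$$

The middle factor is at least $cI$, by Lemma A.1 and (D.1). Thus $G$ is within $O(d^{-1/8})$ of a bounded block triangular matrix whose diagonal blocks have bounded inverses. ∎

Define

$$A_i=\frac1\mu\begin{pmatrix}a_{i0}\\a_i(\beta)\end{pmatrix},\qquad B_t=\frac1\nu\begin{pmatrix}c_{t0}\\c_t(\beta)\end{pmatrix},\qquad K_{it}=\begin{pmatrix}\lambda_i'f_t+e_{it}&0\\0&-H_0\end{pmatrix},$$

so that $\rho_{it}(\theta_0)/(\mu\nu)=A_i'K_{it}B_t$. Let $A_{i0}$ and $B_{t0}$ be the first coordinates. A bar denotes the conditional mean, and a dot the deviation from it. Given $\mathcal F$, all the $A_i$, $B_t$ and $e_{it}$ are independent. The means are bounded, $\bar A_i'\bar K_{it}\bar B_t=0$, and

$$|\dot A_i|_4\le C(pT)^{-1/2},\qquad |\dot B_t|_4\le C(pN)^{-1/2}. \tag{A.6}$$

Put $W_{it}=D_{it}(1+\|x_{it}\|)$ and $\bar W_i=1+(pT)^{-1}\sum_tW_{it}^2$. Then $\|z_{it}\|\le CW_{it}$ and $W_{it}\le W_{it}^2$. Also $EW_{it}^k\le Cp$ for $1\le k\le8$. Expanding the powers and using $pT,pN\ge1$ gives

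$$E\bar W_i^4\le C,\qquad E\Big(\sum_iW_{it}^2\Big)^4\le C(pN)^4,\qquad E\Big(\sum_iW_{it}\bar W_i\Big)^2\le C(pN)^2. \tag{A.7}$$

For the last bound, note that the terms are independent over $i$, and that $\bar W_i$ is at most $W_{it}^2$ plus a variable with bounded fourth moment that is independent of $W_{it}$. The $O_p$ statements below follow from (A.7) by Markov's inequality.

**Lemma A.5.** *Let $\zeta_{it}$ be $\mathcal F$-measurable scalars with $|\zeta_{it}|\le CW_{it}$. Put $\xi_{it}=\zeta_{it}A_i'K_{it}B_t$, $S=\sum\xi_{it}$ and $\varsigma^2=\operatorname{Var}_*S$.*

(a) *$c\sum\zeta_{it}^2\le\varsigma^2=O_p(n)$.*

(b) *If $\sum\zeta_{it}^2\ge cn$, then $S/\varsigma\xrightarrow{d}N(0,1)$.*

(c) *The sums $\sum_i(\sum_t\xi_{it})^2$, $\sum_t(\sum_i\xi_{it})^2$ and $\sum\xi_{it}^2$ are $O_p(n)$. If $\min(N,T)\to\infty$, the first plus the second minus the third equals $\varsigma^2+o_p(n)$.*

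(d) *The conditional variance of $S-\sum\zeta_{it}u_iv_te_{it}$ is at most*

$$C\Big\{\frac1d\sum\zeta_{it}^2+\frac1{pT}\sum_i\Big\|\sum_t\zeta_{it}v_tf_t\Big\|^2+\frac1{pN}\sum_t\Big\|\sum_i\zeta_{it}u_i\lambda_i\Big\|^2\Big\}.$$

*Proof.* Write $S=\sum_iS_i+S_0$, where

$$S_i=\sum_t\zeta_{it}\big(e_{it}A_{i0}B_{t0}+\dot A_i'\bar K_{it}B_t\big),\qquad S_0=\sum_t\Big(\sum_i\zeta_{it}\bar A_i'\bar K_{it}\Big)\dot B_t .$$

Given $\mathcal F$ and $B=(B_t)$, the $S_i$ are independent and centered, and $S_0$ is fixed. Let $S_i^+=\sum_t\xi_{it}=S_i+\sum_t\zeta_{it}\bar A_i'\bar K_{it}\dot B_t$. By (A.6) and the fourth moment inequality,

$$|S_i|_4+|S_i^+|_4\le C\Big(\sum_tW_{it}^2\Big)^{1/2}+C(pT)^{-1/2}\sum_tW_{it}\le C(pT)^{1/2}\bar W_i . \tag{A.8}$$

*Part (a).* The upper bound follows from (A.8) and $E_*S_0^2\le C(pN)^{-1}\sum_t(\sum_iW_{it})^2=O_p(n)$. For the lower bound, $\sum\zeta_{it}e_{it}A_{i0}B_{t0}$ is uncorrelated with the rest of $S$. Its variance is at least $L^{-1}\sum\zeta_{it}^2u_i^2v_t^2$.

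*A variance bound.* We claim that

$$\operatorname{Var}_*\Big(\sum_iS_i^2\Big)+\operatorname{Var}_*\Big(\sum_i(S_i^+)^2\Big)=O_p(n^2/N). \tag{A.9}$$

Apply Efron–Stein to the row variables $(A_i,(e_{it})_t)$ and the column variables $B_t$. Replacing row $i$ changes only the $i$th term. By (A.8), the rows contribute at most $C(pT)^2\sum_i\bar W_i^4=O_p(n^2/N)$.

Replacing $B_t$ changes $S_i$ and $S_i^+$ by at most $CW_{it}(pN)^{-1/2}$ in $L^4$. It therefore changes each sum of squares by at most $C(T/N)^{1/2}\sum_iW_{it}\bar W_i$ in $L^2$. By (A.7), the columns contribute $O_p(T\cdot(T/N)(pN)^2)=O_p(n^2/N)$. This proves (A.9).

*Part (b).* The statement is symmetric in $i$ and $t$. Passing to subsequences, we may assume $N\ge T$, so that $N\to\infty$.

For independent centered $X_k$ and fixed $\tau$, Lindeberg's replacement argument gives

$$\Big|Ee^{\mathrm i\tau\sum X_k}-e^{-\tau^2\sum EX_k^2/2}\Big|\le C|\tau|^3\Big(\sum EX_k^2\Big)^{1/2}\Big(\sum EX_k^4\Big)^{1/2}. \tag{A.10}$$

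Apply this to the $S_i/\varsigma$ given $(\mathcal F,B)$. By (A.8), $\sum_iE_*S_i^4=O_p(n^2/N)=o_p(n^2)$. By (A.9), $\sum_iE_*(S_i^2|B)=\sum_iE_*S_i^2+o_p(n)$. Hence

$$E_*e^{\mathrm i\tau S/\varsigma}=\exp\Big(-\frac{\tau^2}{2\varsigma^2}\sum_iE_*S_i^2\Big)\,E_*e^{\mathrm i\tau S_0/\varsigma}+o_p(1).$$

The variable $S_0$ is a sum of conditionally independent centered terms, one for each cell of $I_2\times J_1$. Their fourth moments add to at most $C(pN)^{-3}\sum_t(\sum_iW_{it})^4=O_p(n)$. A second use of (A.10), with $\varsigma^2=\sum_iE_*S_i^2+E_*S_0^2$, gives $E_*e^{\mathrm i\tau S/\varsigma}\xrightarrow{p}e^{-\tau^2/2}$.

*Part (c).* The orders follow from (A.8), its counterpart for columns, and $|\xi_{it}|_4\le CW_{it}$. The $\xi_{it}$ are conditionally centered, and two of them are independent unless they share a row or a column. So the stated combination has conditional mean exactly $\varsigma^2$.

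By (A.9) and symmetry, the first two sums have conditional variances $O_p(n^2/N)$ and $O_p(n^2/T)$. By Efron–Stein, the conditional variance of the third is at most

$$C\sum_i\Big(\sum_tW_{it}^2\Big)^2+C\sum_t\Big(\sum_iW_{it}^2\Big)^2=O_p(n^2/N+n^2/T).$$

Chebyshev's inequality completes the proof of (c).

*Part (d).* The variable in question equals

$$\sum\zeta_{it}e_{it}(A_{i0}B_{t0}-u_iv_t)+\sum\zeta_{it}\dot A_i'\bar K_{it}\dot B_t+\sum_i\dot A_i'\sum_t\zeta_{it}\bar K_{it}\bar B_t+S_0 .$$

Each of the first two sums has uncorrelated terms, with variances at most $C\zeta_{it}^2/d$. The vector $\bar K_{it}\bar B_t=v_t(\lambda_i'f_t,-(H_0Qf_t)')'$ is a bounded matrix that does not depend on $t$, times $v_tf_t$. Likewise, $\bar A_i'\bar K_{it}$ is $u_i\lambda_i'$ times a bounded matrix that does not depend on $i$. Now apply (A.6) to the last two sums. ∎

### A.3. Proof of Theorems 2.1 and 2.2

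*Uniform approximation.* The function $M$ is a cubic polynomial in $\theta-\theta_0$. Each coefficient is a sum of a bounded number of terms

$$n^{-1}\sum\zeta_{it}k_{it}A_i^\flat B_t^\flat .$$

Here $\zeta_{it}$ is $\mathcal F$-measurable with $|\zeta_{it}|\le CW_{it}^2$, and $k_{it}$ is $1$ or $e_{it}$. The scalars $A_i^\flat$ and $B_t^\flat$ are coordinates of $A_i$ and $B_t$, or of the same sums with a regressor in place of $U(\beta)$. They have bounded means and satisfy (A.6). By Efron–Stein, such a term has conditional variance at most

$$\frac C{n^2}\Big\{\frac1{pT}\sum_i\Big(\sum_tW_{it}^2\Big)^2+\frac1{pN}\sum_t\Big(\sum_iW_{it}^2\Big)^2+\sum W_{it}^4\Big\}=O_p(1/n).$$

So the coefficients of $M-\bar M$ are $O_p(n^{-1/2})$. Those of $\bar M$ are bounded, by (A.1). Proposition 2.1 gives $\bar M(\theta_0)=0$, and hence $M(\theta_0)=O_p(n^{-1/2})$.

*Existence and expansion.* By Lemma A.4, there is a constant $c_1>0$ such that $\theta\mapsto\theta+G^{-1}M(\theta)$ has Lipschitz constant at most $1/2$ on the ball $\|\theta-\theta_0\|\le c_1$. The map sends this ball into itself. So $M$ has exactly one zero $\theta^\dagger$ in the ball, and $\|\theta^\dagger-\theta_0\|\le2\|G^{-1}M(\theta_0)\|$. A Taylor expansion gives

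$$\theta^\dagger-\theta_0=G^{-1}M(\theta_0)+O_p(1/n). \tag{A.11}$$

*Selection of the root.* The last $r^2$ equations in $M(\theta)=0$ are linear in $H-H_0$. Their coefficient matrix is $-G_{22}+O(\|b-\beta\|)+o_p(1)$, and their constant term is $O(\|b-\beta\|)+o_p(1)$. Hence there is a constant $c_2>0$ such that every zero with $\|b-\beta\|\le c_2$ lies in the ball.

Choose $d_0$ so that Lemma A.2 gives $\|\tilde\beta-\beta\|\le c_2/3$. Any zero whose slope is at least as close to $\tilde\beta$ as that of $\theta^\dagger$ then has $\|b-\beta\|\le c_2$. Thus $\hat\theta=\theta^\dagger$, which proves Theorem 2.1.

*Normality.* Let $V$ be the upper left block of $G^{-1}\operatorname{Var}_*\{M(\theta_0)\}G'^{-1}$. For an $\mathcal F$-measurable unit vector $\ell\in\mathbb R^K$, put $\zeta_{it}=(\ell',0)G^{-1}z_{it}$. By (A.5),

$$(\ell',0)=n^{-1}\sum\zeta_{it}u_iv_tw_{it}' .$$

Cauchy–Schwarz and (A.1) then give $\sum\zeta_{it}^2\ge cn$. In the notation of Lemma A.5, $\ell'V\ell=\varsigma^2/n^2$, and (A.11) gives $\ell'(\hat\beta-\beta)=S/n+O_p(1/n)$.

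Part (a) of the lemma shows that $nV$ and $(nV)^{-1}$ are $O_p(1)$. Now take $\ell$ proportional to $V^{-1/2}\ell_0$ for a fixed vector $\ell_0$. Part (b) and the Cramér–Wold device give the normal limit.

*Variance estimation.* The uniform approximation gives $\hat G/(n\mu\nu)=-G+o_p(1)$. Suppose first that (2.3) is evaluated at $\theta_0$. Lemma A.5(c), applied to linear combinations of $z_{it}$, gives

$$\hat\Sigma/(n\mu^2\nu^2)=n\operatorname{Var}_*\{M(\theta_0)\}+o_p(1).$$

It remains to replace $\theta_0$ by $\hat\theta$. We have $|\rho_{it}(\hat\theta)-\rho_{it}(\theta_0)|/(\mu\nu)\le\|\hat\theta-\theta_0\|Y_{it}$, where $Y_{it}$ is a constant times the sum of the absolute coefficients of the polynomial $\rho_{it}/(\mu\nu)$. It satisfies $|Y_{it}|_2\le C(1+\|x_{it}\|)$. The squared changes in the normalized row sums therefore add to at most

$$O_p(1/n)\sum_i\Big(\sum_tW_{it}Y_{it}\Big)^2=O_p(n/N).$$

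For the column sums the total is $O_p(n/T)$, and for the single cells it is $O_p(1)$. All three totals are $o_p(n)$. Cauchy–Schwarz and Lemma A.5(c) show that the replacement is negligible. Hence $n(\hat V-V)=o_p(1)$. ∎

## Appendix B. Proofs for Section 3

*Proof of Theorem 3.1 and Corollary 3.1.* Fix a rotation, and let sums run over its target block. Apply Lemma A.3 with $x^\circ=x^\perp$. By Lemma A.2, replacing $\tilde\omega_i$ by $\sigma_i^{-2}$ changes $\kappa$ by $o_p(1)$. After this replacement, $\kappa\to0$ by (E.2) and Cauchy–Schwarz. So $\|\tilde x-x^\perp\|_n=o_p(1)$. With Lemmas A.1 and A.2, this gives

$$\hat\Omega=\frac1n\sum\frac{p_{it}}{\sigma_i^2}E(x^\perp_{it}x^{\perp\prime}_{it})+o_p(1). \tag{B.1}$$

Let $\zeta_{it}$ be one of the first $K$ coordinates of $z_{it}$. Let $\zeta^\perp_{it}$ be the same coordinate of $D_{it}x^\perp_{it}/(\sigma_i^2u_iv_t)$, and put $\Delta_{it}=\zeta_{it}-\zeta_{it}^\perp$. Lemma A.2 and (A.1) then give $\sum\Delta_{it}^2=o_p(n)$, and so $\sum|\Delta_{it}|=o_p(n)$. Also $|\Delta_{it}|\le CW_{it}$.

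We show that the bound in Lemma A.5(d) is $o_p(n)$. Its first term is $O_p(n/d)$. For the second term, Cauchy–Schwarz and (A.7) give

$$\sum_i\Big(\sum_t|\Delta_{it}|\Big)^2\le\Big(\sum|\Delta_{it}|\Big)^{1/2}\Big(C\sum_i(pT\bar W_i)^3\Big)^{1/2}=o_p\big(N(pT)^2\big).$$

The vector $\sum_t\zeta^\perp_{it}v_tf_t$ has variance $O(pT)$. Its mean is $p\sigma_i^{-2}\sum_tv_tE(x^\perp_{it})f_t$, with $x^\perp_{it}$ read as the chosen coordinate. By (E.2) and $pT\to\infty$,

$$\sum_iE\Big\|\sum_t\zeta^\perp_{it}v_tf_t\Big\|^2=o\big(N(pT)^2\big).$$

The second term is therefore $o_p(n)$. The third is handled in the same way, with rows and columns exchanged.

In addition, $\sum\Delta_{it}u_iv_te_{it}$ has conditional variance $o_p(n)$. So the first $K$ coordinates of $M(\theta_0)$ equal $n^{-1}\sum D_{it}\sigma_i^{-2}x^\perp_{it}e_{it}+o_p(n^{-1/2})$. Lemma A.4 gives $G_{11}=\hat\Omega+o_p(1)$ and $G_{12}=o_p(1)$. Multiplying (A.11) by $G$ and keeping the first $K$ rows, we obtain

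$$\hat\Omega(\hat\beta-\beta)=\frac1n\sum\frac{D_{it}}{\sigma_i^2}x^\perp_{it}e_{it}+o_p(n^{-1/2}).$$

For rotation $k$ we have $\hat\Omega=\hat S_k/n$, and the nine target blocks partition the table. Adding the last display and (B.1) over the rotations proves the theorem.

The terms $D_{it}\sigma_i^{-2}x^\perp_{it}e_{it}$ are independent and centered. Their variances add to $n\Omega$ and their fourth moments to $O(n)$. Lyapunov's theorem gives the corollary. ∎

*Proof of Proposition 3.1.* Write $g^\perp_{it}=\Phi_t\lambda_i+\Psi_if_t$, with bounded $K\times r$ matrices $\Phi_t$ and $\Psi_i$. For $h\in\mathbb R^K$, consider the parameters

$$\beta+h/\sqrt n,\qquad \lambda_i-\Psi_i'h/\sqrt n,\qquad f_t-\Phi_t'h/\sqrt n .$$

The conditional mean of $y_{it}$ moves by $h'x^\perp_{it}/\sqrt n+O(1/n)$. The log likelihood ratio is therefore

$$n^{-1/2}h'\sum_{i=1}^N\sum_{t=1}^TD_{it}\sigma_i^{-2}x^\perp_{it}e_{it}-\tfrac12h'\bar\Omega h+o_p(1).$$

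This submodel is locally asymptotically normal with information $\bar\Omega$, and the convolution theorem [23, Chapter 8] gives the bound. By Theorem 3.1 and Le Cam's third lemma, $\hat\beta^*$ is regular in the submodel and attains the bound. ∎

## Appendix C. Proofs for Sections 4 and 5

*Proof of Theorem 4.1(i).* Draw independent uniform signs $s_i$ and $s^*_t$. Given these, let the cells be independent, with $x_{it}\in\{-1,1\}$ of mean $s_is^*_t/2$. Under the two hypotheses $\pm$, set

$$\beta=\pm1/4,\qquad \lambda_i=\mp s_i/2,\qquad f_t=s^*_t .$$

Let $y_{it}\in\{-1,1\}$ have conditional mean $x_{it}\beta+\lambda_if_t$, which lies in $[-3/4,3/4]$. Every resulting model belongs to $\mathcal M$.

View the recorded cells as the edges of a bipartite graph. If the graph is a forest, the products $s_is_t^*$ on its edges are independent uniform signs. Since $E(s_is^*_t|x_{it})=x_{it}/2$, we get $E(y_{it}|x_{it})=0$ after averaging over the signs. The recorded values of $x$ and $y$ are then independent uniform signs under both hypotheses.

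The expected number of cycles is at most $\sum_{k\ge2}(NTp^2)^k/(2k)$. This is at most $1/48$, because $NTp^2\le1/4$. The two mixtures are thus within $1/48$ in total variation. The events $|\hat b-1/4|<1/4$ and $|\hat b+1/4|<1/4$ are disjoint, and the claim follows. ∎

*Proof of Theorem 4.1(ii) and (iii).* Assume $N\ge T$. Otherwise exchange the two indices in the construction.

Draw $\gamma_i$ independently and uniformly from $[-1,1]$. Given these, let $x_{it}\in\{-1,1\}$ be independent with mean $\gamma_i$, and let $e_{it}$ be independent standard normal variables. For fixed $s>0$ and $k\in\{1,3\}$, put $h=s/\sqrt n$ and

$$\beta=h,\qquad f_t=1,\qquad \lambda_i=1-hk\gamma_i .$$

Then $x^\perp_{it}=x_{it}-\gamma_i$, Assumption E holds, and $\Omega=N^{-1}\sum_i(1-\gamma_i^2)\to2/3$ in probability. With probability tending to one, the model belongs to $\mathcal M$. Let $P_h$ be the law of the data with the $\gamma_i$ integrated out, and let $P_0$ be the law for $h=0$.

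Consider one unit, with $m$ recorded cells whose regressors sum to $X$. Let $\gamma$ and $\gamma^*$ be independent draws from the posterior of $\gamma_i$ given these regressors, and put

$$Z=\sum_tD_{it}(x_{it}-k\gamma)(x_{it}-k\gamma^*).$$

The law of $(D,x)$ does not depend on $h$, and the units are independent. The formula for the second moment of a Gaussian likelihood ratio gives

$$1+\chi^2(P_h,P_0)=\big(Ee^{h^2Z}\big)^N .$$

Here $|Z|\le16m$, and $m$ is binomial with mean $pT=n/N\le2d$, which is bounded. Hence $Ee^{h^2Z}\le1+h^2EZ+C'h^4Em$ for a constant $C'$, and

$$\log\{1+\chi^2(P_h,P_0)\}\le s^2\,EZ/Em+o(1). \tag{C.1}$$

The posterior mean of $\gamma_i$ is $X/(m+2)$, and $E(X^2|m)=m(m+2)/3$. Therefore

$$E(Z|m)=m-\frac{2km}3+\frac{k^2m^2}{3(m+2)} .$$

For (ii), take $k=3$. Then $E(Z|m)=2m(m-1)/(m+2)\le m(m-1)$, so $EZ/Em\le pT\to0$. By (C.1), $P_h$ and $P_0$ merge in total variation. With $s=3w$, the events $\sqrt n|\hat b|\le w$ and $\sqrt n|\hat b-h|\le w$ are disjoint, and (ii) follows.

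For (iii), take $k=1$. Then $E(Z|m)=\frac23m\{1-1/(m+2)\}$. The size-biased version of $m$ has mean at most $1+pT$. Jensen's inequality under that law gives

$$\frac{EZ}{Em}\le\frac23\Big(1-\frac1{3+2d}\Big).$$

Since $d$ is bounded, (C.1) yields $\limsup\{1+\chi^2(P_h,P_0)\}<e^{2s^2/3}$.

Suppose that the normal limit in (iii) held along every admissible sequence. It would then hold uniformly over the admissible models in this construction. So $\sqrt n\,\hat b$ would converge to $N(0,3/2)$ under $P_0$ and to $N(s,3/2)$ under $P_h$. These two laws have $1+\chi^2=e^{2s^2/3}$. But the $\chi^2$ divergence cannot increase when the data are reduced to a statistic, and it is lower semicontinuous under weak convergence. This is a contradiction. ∎

*Proof of Proposition 5.1.* Let $\mathrm{SSR}_0=\sum_{\mathcal P}D_{it}e_{it}^2$. The bound (A.2) holds for each $k\le r_{\max}$, with constants that may depend on $r_{\max}$. Since $q\ge0$, and the true model is feasible for $k\ge r$,

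$$\mathrm{SSR}_0-Cn\delta\le\mathrm{SSR}(k)\le\mathrm{SSR}_0\qquad(r\le k\le r_{\max}).$$

For $k<r$, condition (D.2) gives $q\ge c\|b-\beta\|^2$. By (D.1), every matrix of rank below $r$ has mean squared distance at least $L^{-2}$ from $(\lambda_i'f_t)$ on $I_3\times J_3$. This gives $q\ge c-C\|b-\beta\|^2$. Together the two bounds show that $q$ is bounded away from zero, so

$$\mathrm{SSR}(k)\ge\mathrm{SSR}_0+cn-Cn\delta\qquad(k<r).$$

The threshold in the definition of $\hat r$ is $nd^{-1/4}(1+o_p(1))$. For large $d$, it lies strictly between $Cn\delta$ and $cn-Cn\delta$. Hence $\hat r=r$ with probability tending to one. ∎
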